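\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bH}{\mathbf H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cX}{\mathcal X}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\bX}{\mathbb X}
\newcommand{\bY}{\mathbb Y}
\newcommand{\bV}{\mathbb V}
\newcommand{\bD}{\mathbb D}
\newcommand{\fK}{\mathfrak K}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\erf}{\operatorname{erf}}
\newcommand{\av}{\operatorname{av}}

\title{Carslaw's Heat Kernel and the Branched Mean Curvature Flow.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
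In Donaldson's adiabatic description of $G_2$-manifolds fibred by K3 surfaces, the Laplacian flow becomes the mean curvature flow of a spacelike submanifold branched along a link. Adapting the heat kernel method of Chen and Wang, we prove a parabolic Schauder estimate which controls the motion of the link. We deduce that the branched flow has a unique short time solution, whose branch locus is real analytic, and that branched maximal sections are dynamically stable and satisfy a local Torelli theorem.
\end{abstract}

\section{Introduction.}

Let $B$ be a closed connected manifold of dimension $n\ge2$, and let $L\subset B$ be a closed submanifold of codimension two. Let $\bH$ be a flat affine bundle over $B\setminus L$ whose bundle of translations $H$ carries a parallel nondegenerate symmetric form $\langle\ ,\ \rangle$. We assume that the monodromy around each meridian of $L$ is the orthogonal reflection in a nondegenerate hyperplane. A section $h$ of $\bH$ is \emph{positive} if $g=\langle dh,dh\rangle$ is positive definite. In a flat trivialization it is then a spacelike immersion, with mean curvature vector $\Delta_gh$. When the form has signature $(n,q)$ and $\Delta_gh=0$, the section is called \emph{maximal}.

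These objects are the basis of Donaldson's program \cite{D1} for $G_2$-manifolds with a coassociative fibration by small K3 surfaces. There $n=3$, the fibre of $H$ is $H^2(K3;\R)=\R^{3,19}$, the link $L$ parametrizes the nodal fibres, and the reflections are those of Picard and Lefschetz. In the formal limit where the fibres collapse, closed $G_2$-structures become positive sections, torsion-free ones become maximal sections, and Bryant's Laplacian flow becomes mean curvature flow. Along $L$ the sections branch like $\re z^{3/2}$.

Three theorems underlie the local theory in seven dimensions: short time existence for the Laplacian flow (Bryant--Xu \cite{BX}), the local Torelli theorem (Joyce \cite{J}), and dynamical stability (Lotay--Wei \cite{LW}). In this paper we prove their adiabatic counterparts in the presence of singular fibres. To our knowledge all three were open for $L\neq\emptyset$. The results are Theorems \ref{main} and \ref{stab}, and Figure 1 shows how the proofs fit together.

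Let us recall the earlier work. Without branching, spacelike mean curvature flow in higher codimension was studied by Li--Salavessa \cite{LS}, and by Lambert--Lotay \cite{LL} with applications to $G_2$ geometry. With branching one meets a free boundary of codimension two. Donaldson \cite{D2} treated the linear elliptic model, the deformation of two-valued harmonic functions, by the Nash--Moser method; a proof in Banach spaces has recently appeared in \cite{Ban}. Related deformation theories are due to Takahashi \cite{T} and Parker \cite{P} for spinors, and to He \cite{He} for special Lagrangians. Simon--Wickramasekera \cite{SW} and Krummel \cite{K} constructed branched minimal graphs whose branch set is held in place by a rotational symmetry. The exponent $3/2$ also governs the thin obstacle problem. The regular free boundary of a given solution of that problem is analytic in the elliptic case \cite{KPS} and smooth in the parabolic case \cite{BSZ}.

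We now define the sections we work with. Identify a neighbourhood of $L$ with a disc bundle in the normal bundle $N$, equipped with a Euclidean metric. We use local coordinates $x=(z,s)\in\C\times\R^{n-2}$, where $z=re^{i\theta}$ is an isometric fibre coordinate. Near $L$ we have $\bH=\bH^+\times H^-$. The bundle of mirrors $\bH^+$ extends across $L$, and $H^-$ is a flat line bundle with monodromy $-1$. Accordingly $h=(h^+,h^-)$, and we regard $h^-$ as an \emph{odd} function, one which changes sign around $L$. For $b,\mu\in\C$ with $|\mu|<1$, put
\[
\Pi(b,\mu;z)=\re\big(b\,z^{3/2}(1+\mu\bar z/z)^{3/2}\big).
\]
A positive definite form $g$ on $T_yB$, $y\in L$, determines a unique $\mu(g)$ in the unit disc for which $dz+\mu(g)d\bar z$ is a null covector. The functions $\Pi(b,\mu(g);\cdot)$ are exactly the odd $g$-harmonic functions of $z$ which are homogeneous of degree $3/2$. Invariantly, $b$ lies in a real vector bundle of rank two over $L$.

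\begin{defi}\label{branched}
Let $0<\alpha<1$. A positive section $h$, locally $C^{2+\alpha}$ on $B\setminus L$, is $\alpha$-branched if
\begin{enumerate}
\item $h^+$ is $C^{1+\alpha}$ across $L$ with second derivatives $O(r^{\alpha-1})$, and $g=\langle dh^+,dh^+\rangle$ is positive definite along $L$;
\item $h^-=\Pi(b,\mu(g);z)+O(r^{3/2+\alpha})$, where $b\in C^\alpha(L)$ vanishes nowhere.
\end{enumerate}
The error terms are measured in the scaled H\"older norms of Section \ref{setup}. An $\alpha$-branched family $h(t)$ is defined in the same way, with parabolic norms.
\end{defi}

The model is $h(z,s)=(z,s,\re z^{3/2})$. The \emph{branched mean curvature flow} is the equation
\begin{equation}\label{flow}
(\partial_th)^\perp=\Delta_gh\qquad\text{on }B\setminus L
\end{equation}
for an $\alpha$-branched family. It is invariant under \emph{reparametrizations}. These are families $\Psi_t$ of diffeomorphisms of $(B,L)$ with $\Psi_0=\mathrm{id}$ and with the regularity required of $h^+$. The section $h\circ\Psi$ is defined by parallel transport along the paths $t\mapsto\Psi_t(x)$.

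Although $L$ is fixed in $B$, its image is unknown. If the solution is written as a graph and the branch set is kept fixed, then the heat equation generally creates a term $\re(c\,z^{1/2})$ in $h^-$. Its gradient is unbounded, and in signature $(n,q)$ positivity is lost at once. The branch set must move so that this term never appears.

\begin{thm}\label{main}
Let $h_0$ be an $\alpha$-branched section, in any dimension and signature. Then there are $T>0$ and an $\alpha$-branched solution $h(t)$, $t\in[0,T]$, of \eqref{flow} with $h(0)=h_0$. Moreover,
\begin{itemize}
\item two $\alpha$-branched solutions with the same initial value differ by a reparametrization for as long as both exist;
\item for $0<t<T$ the branch locus is real analytic in space and time: the image of $(y,t)\mapsto(h^+(y,t),t)$, $y\in L$, is an immersed analytic submanifold. The tangent space and the leading term of $h^-$ vary analytically along it.
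\end{itemize}
\end{thm}

\begin{rmk}
There is no loss in the exponent $\alpha$, so the flow can be restarted from $h(T)$. The flux of $\partial_th$ through $\{r=\epsilon\}$ is $O(\epsilon^\alpha)$, and therefore $\frac{d}{dt}\mathrm{Vol}=-\int\langle\Delta_gh,\Delta_gh\rangle$, with no contribution from $L$. Thus in signature $(n,q)$ our solution is the upward gradient flow of the volume.
\end{rmk}

Next we vary the affine bundle. Let $\Theta$ be a finite dimensional space of smooth closed $H$-valued $1$-forms which, near $L$, take values in $H^+$ and extend smoothly across $L$. Replacing $dh$ by $dh+\vartheta$, for $\vartheta\in\Theta$, defines a new flat structure $\bH_\vartheta$ on the same smooth bundle. The local system $H^-$ has no cohomology on the punctured neighbourhood of $L$. So $\Theta$ can be chosen to represent every class in $H^1(B\setminus L;H)$ which vanishes on the meridians, that is, every deformation of $\bH$ with $H$ fixed. In Donaldson's setting this varies the cohomology class of the $G_2$ form.

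\begin{thm}\label{stab}
Suppose the signature is $(n,q)$ and $h_*$ is a maximal $\alpha$-branched section. Let $\fK$ be the space of parallel sections of $H$ which are everywhere normal to $h_*$. There are $\delta>0$ and, for small $\vartheta\in\Theta$, maximal $\alpha$-branched sections $h_\vartheta$ of $\bH_\vartheta$, analytic in $\vartheta$ and equal to $h_*$ at $\vartheta=0$, such that the following hold.
\begin{itemize}
\item The flow from any $\alpha$-branched section of $\bH_\vartheta$ close to $h_*$ exists for all time. Suitably parametrized, it converges at the rate $e^{-\delta t}$ to $h_\vartheta+c$ for some $c\in\fK$.
\item Every maximal $\alpha$-branched section of $\bH_\vartheta$ close to $h_*$ equals $h_\vartheta$, up to a diffeomorphism of $(B,L)$ and a translation in $\fK$.
\end{itemize}
Closeness and convergence refer to the norm of the space $\bX$ of Section \ref{setup}.
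\end{thm}

\begin{rmk}
By Theorem \ref{main}, the branch locus of a maximal section is analytic. Both theorems concern the adiabatic equations. We do not construct $G_2$ metrics from their solutions, and we do not treat the long time behaviour of the flow far from a maximal section.
\end{rmk}

Both theorems rest on a Schauder estimate on $\R^n=\C\times\R^{n-2}$, with $L=\{z=0\}$.

\begin{thm}\label{schauder}
Let $0<\alpha<1$ and $T\le1$. Let $f^+\in\cC^0_{\alpha-1}$ be single-valued and $f^-\in\cC^0_{\alpha-1/2}$ be odd, both supported in $\{|x|\le1\}\times[0,T]$. Then the problems
\[
(\partial_t-\Delta)v^\pm=f^\pm\quad\text{on }\{z\neq0\},\qquad v^\pm(\cdot,0)=0,
\]
have unique bounded solutions of the same parity as $f^\pm$. On $\{|x|\le2\}$ they satisfy
\[
\|v^+\|_{\cX^+}\le C\|f^+\|_{\cC^0_{\alpha-1}},\qquad
\|v^-\|_{\cX^-}\le C\|f^-\|_{\cC^0_{\alpha-1/2}},\qquad C=C(n,\alpha).
\]
\end{thm}

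The norms are defined in Section \ref{setup}. The second estimate says that
\[
v^-=\re(c_1z^{1/2}+c_3z^{3/2})+O(r^{3/2+\alpha}),\qquad c_1\in C^{1+\alpha},\quad c_3\in C^\alpha .
\]
The coefficient $c_1$ will give the displacement of the branch locus, and $c_3$ the variation of $b$.

Theorem \ref{schauder} comes in turn from the heat kernel of the cone of angle $4\pi$. Write $X=(x,t)$ and $d(X,X')=|x-x'|+|t-t'|^{1/2}$. For $\tau=t-t'>0$, the kernels acting on single-valued and on odd functions are
\begin{equation}\label{carslaw}
K^+(X,X')=\frac{e^{-|x-x'|^2/4\tau}}{(4\pi\tau)^{n/2}},\qquad
K^-=K^+\erf\Big(\frac{\re\big(z^{1/2}\,\overline{z'^{1/2}}\big)}{\sqrt\tau}\Big).
\end{equation}
Both vanish for $\tau\le0$. The second formula is Carslaw's \cite{C}.

\begin{thm}\label{kernel}
We have $|K^-|\le K^+\le Cd(X,X')^{-n}$. For $p=(0,s_0,t_0)$ and $d=d(p,X')>0$ there is a function
\[
K^-_p(X,X')=\re\big((k_1+k_2\cdot(s-s_0))z^{1/2}+k_3z^{3/2}\big),
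\]
whose coefficients depend only on $p$ and $X'$ and vanish for $t'\geq t_0$, such that
\begin{enumerate}
\item $|k_1|\le Cd^{-n-1/2}$ and $|k_2|+|k_3|\le Cd^{-n-3/2}$;
\item $|K^--K_p^-|(X,X')\le Cd(p,X)^{5/2}d^{-n-5/2}$ whenever $d(p,X)\le d/2$.
\end{enumerate}
\end{thm}

Our strategy is the one which Chen and Wang \cite{CW}, following Donaldson \cite{D0}, used for the conical K\"ahler--Ricci flow. One starts from Carslaw's representation of the heat kernel of a cone, derives a Schauder estimate in a space adapted to its expansion at the vertex, and closes a contraction in that space. In \cite{CW} the angle is less than $2\pi$ and the divisor is fixed. Here two modes of the kernel are too singular to be absorbed in an error term, and we turn their coefficients into unknowns.

To avoid losing derivatives, we extend these coefficients off $L$ by smoothing at the scale $r$. This is Whitney's device, familiar in free boundary problems; compare \cite{Ban} for the linear elliptic problem. The proof of analyticity is a variant of Angenent's parameter trick \cite{A}.

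\[
\begin{array}{ccccccc}
\text{T\ref{kernel}, L\ref{rep}}&\to&\text{T\ref{schauder}}&\to&\text{T\ref{short}}&\to&\text{T\ref{main}}\\
&&&\nearrow&\downarrow&&\downarrow\\
&&\text{L\ref{form}, L\ref{lower}, L\ref{model}}&&\text{T\ref{long}}&\to&\text{T\ref{stab}}
\end{array}
\]
\begin{center}
Figure 1: the dependence among the theorems (T) and the main lemmas (L).
\end{center}

After Section \ref{setup}, which fixes the norms and states two theorems on the linearized flow, the argument has three parts:
\begin{enumerate}
\item the nonlinear theorems, assuming the linear ones (Section \ref{nonlinear});
\item the Schauder theory, assuming Theorem \ref{kernel} (Sections \ref{representation} and \ref{potential});
\item the expansion of the kernel, and decay for large time (Sections \ref{expansion} and \ref{decay}).
\end{enumerate}
The lower order terms are estimated in Section \ref{appendix}.

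\section{Setting up: norms, gauge and the linear statements.}\label{setup}

Let $J$ be a compact time interval. All H\"older spaces are parabolic. Thus $v\in C^{1+\alpha}$ means that $v$ and $\partial v$ are in $C^\alpha$ and that $v$ is $\frac{1+\alpha}2$-H\"older in time. Here $\partial$ denotes spatial derivatives, and we write $\bD=(\partial^2,\partial_t)$. Global norms are defined with a finite atlas. Away from $L$ they are the ordinary $C^\alpha$ and $C^{2+\alpha}$ norms.

For $X=(z,s,t)$ with $r=|z|>0$, let $p=p(X)=(0,s,t)$ and
\[
Q(X)=\{(x',t'):\ |x'-x|<r/4,\ |t'-t|<r^2/16,\ t'\in J\}.
\]
Let $\|v\|_{k,X}$ be the $C^{k+\alpha}$ norm of $v$ on $Q(X)$ after this cylinder is rescaled to unit size. We write $v=O(r^\sigma)$ on $Q(X)$ if $\|v\|_{2,X}\le Cr^\sigma$. We use three spaces.
\begin{itemize}
\item $\cC^k_\sigma$ has the norm $\sup_Xr^{-\sigma}\|v\|_{k,X}$. The space $\cC^0_0$ is a Banach algebra, and $\cC^0_\sigma$ is a module over it.
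\item $\cX^+$ consists of the $v\in C^{1+\alpha}$ with $\bD v\in\cC^0_{\alpha-1}$. For such $v$ we have $v-v_p=O(r^{1+\alpha})$ on $Q(X)$, where $v_p$ is the first order spatial Taylor polynomial at $p$.
\item $\cX^-$, on $\R^n$, consists of the odd $v$ for which there are complex functions $c_1\in C^{1+\alpha}$ and $c_3\in C^\alpha$ on $L\times J$ such that $v-v_p=O(r^{3/2+\alpha})$ on every $Q(X)$. Here, for $p=(0,s_0,t_0)$,
\begin{equation}\label{jet}
v_p=\re\big((c_1(p)+\partial_sc_1(p)\cdot(s-s_0))z^{1/2}+c_3(p)z^{3/2}\big).
\end{equation}
The norm is the sum of the norms of $c_1,c_3$ and the best constant in the error term.
\end{itemize}
Definition \ref{branched} means that $h^+\in\cX^+$, and that on every $Q(X)$
\[
h^--\Pi\big(b(p),\mu(g(p));\cdot\big)=O(r^{3/2+\alpha}).
\]

\medskip\noindent\textbf{Extension from $L$.}
Let $\varrho(s',t')$ be a mollifier which is even in $s'$ and compactly supported in $\{|s'|<1,\ 0<t'<1\}$. Let $f$ be a section, over $L\times J$, of a vector bundle on $L$. Continue it to earlier times by its initial value. Split it by a partition of unity on $L$, replace each piece $f_i$ by
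\[
\int f_i(s-rs',t-r^2t')\varrho(s',t')\,ds'dt'
\]
in its chart, and add the results. This defines a section $Ef$ of the pulled back bundle on $\{r<r_0\}$, for a small $r_0\le1/10$. It has two evident properties.
\begin{itemize}
\item[(E1)] $Ef(X)$ depends only on the values of $f$ within distance $Cr$ of $p(X)$, at times in $[t-r^2,t]$. Each scaled derivative $r^{i+2j}\partial^i\partial_t^jEf$ is bounded by a constant times the supremum of these values.
\item[(E2)] $Ef-f=O(r^2)$ if $f$ is smooth and independent of time.
\end{itemize}
Subtracting from $f$ its value or its Taylor polynomial at $p$, we find on $Q(X)$
\begin{equation}\label{ext}
Ef-f(p)=O(r^\alpha)\|f\|_{C^\alpha},\qquad Ef-f_p=O(r^{1+\alpha})\|f\|_{C^{1+\alpha}}.
\end{equation}
In particular $E$ maps $C^{1+\alpha}$ to $\cX^+$. The constants are uniform as $J$ shrinks. We fix a smooth function $\eta(r)$, supported in $\{r<r_0\}$ and equal to $1$ for $r\le r_0/2$.

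\medskip\noindent\textbf{The unknowns.}
Fix an $\alpha$-branched reference section $h_0$. Let $\bX$ be the affine Banach space of pairs $U=(u,b)$, where $u$ is a section of $\bH$ and
\[
u^+\in\cX^+,\qquad u^-\in\cC^2_{3/2+\alpha},\qquad b\in C^\alpha(L\times J).
\]
Put
\begin{equation}\label{chart}
\begin{gathered}
\Lambda=(A,\beta)=\big(E(du^+|_L),Eb\big),\qquad \Pi(\Lambda;z)=\Pi(\beta,\mu(\langle A,A\rangle);z),\\
h(U)=u+\big(0,\eta\,\Pi(\Lambda;z)\big).
\end{gathered}
\end{equation}
If $r_0$ is small, $\langle A,A\rangle$ is positive definite whenever $du^+|_L$ is uniformly close to $dh_0^+|_L$. By \eqref{ext}, $h(U)$ then has the expansion required in Definition \ref{branched}. Conversely, every $\alpha$-branched family with $dh^+|_L$ close to $dh_0^+|_L$ is $h(U)$ for a unique $U$. Let $U_0$ correspond to the constant family $h_0$.

\medskip\noindent\textbf{The gauge.}
Choose a smooth bundle map $P:H\to TB$ such that $P\,dh_0$ is uniformly close to the identity. We require that on $\{r<r_0\}$ it factor through $H^+$ and extend smoothly across $L$. To obtain $P$, patch together left inverses of $dh_0$ and $dh_0^+$, and approximate. Let $P^\dagger:TB\to H^+$ be a smooth right inverse of $P$ on $\{r<r_0\}$. The projection onto $\ker P$ along the tangent space of $h$ is $\pi_h=1-dh\,(P\,dh)^{-1}P$. So \eqref{flow} is equivalent to
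\begin{equation}\label{F}
F(U):=\pi_h\big(\partial_th-g^{ij}\partial_i\partial_jh\big)=0,\qquad h=h(U).
\end{equation}
This expression does not depend on the coordinates, because $\pi_h$ kills the Christoffel terms. Let $\bY$ be the space of sections $f$ of $\ker P$ with $f^+\in\cC^0_{\alpha-1}$ and $f^-\in\cC^0_{\alpha-1/2}$.

Regard $N$ as the vertical directions of the disc bundle. Let $\bV$ be the space of those differences $W=(u,b)$ of elements of $\bX$ for which
\begin{equation}\label{gauge}
Pu=\eta\,Ea\quad\text{for some }a\in C^{1+\alpha}(L\times J;N).
\end{equation}
Then $a=Pu|_L$ and $u=w+\eta P^\dagger Ea$ with $Pw=0$. We identify $W$ with the triple $(w,a,b)$. The subspace with zero initial values is $\bV_0$.

A \emph{cutoff} is a smooth function $\chi(x,t)$ which is independent of $z$ near $L$. It acts on $\bV$ by $\chi\cdot W=(\chi w,\chi a,\chi b)$.

\medskip\noindent\textbf{The structure of the equation.}
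In a chart of $\{r<r_0\}$, set
\begin{gather*}
Y'=(du^+-A,\ r\partial\Lambda,\ r^{-1/2}\partial u^-),\qquad Z=(\Lambda,Y'),\\
Y=(Y',\ r^2\bD\Lambda,\ r\bD u^+,\ r^{1/2}\bD u^-).
\end{gather*}
In charts outside the support of $\eta$, set $Z=du$ and $Y=\bD u$. By \eqref{ext}, $Z\in\cC^0_0$ and $Y\in\cC^0_\alpha$ are bounded affine functions of $U$. We denote their linear parts by $\dot Z$ and $\dot Y$.

\begin{lem}\label{form}
When $Z$ is uniformly close to $Z(U_0)$, we have near $L$
\begin{equation}\label{normal}
(rF^+,r^{1/2}F^-)=M(r,\theta,s,Z)\,Y+rM_1(r,\theta,s,Z),
\end{equation}
where $M$ and $M_1$ are smooth up to $r=0$ and analytic in $Z$. On this open subset of $\bX$, the map $F$ is real analytic with values in $\bY$.
\end{lem}

\begin{proof}
The function $r^{-3/2}\Pi(\Lambda;z)$ is analytic in $(\theta,\Lambda)$. Hence $r^{-1/2}\partial h^-$ is a function of $(r,\theta,Z)$ of the stated kind. So is
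\[
g=\langle du^+,du^+\rangle\pm r\,(r^{-1/2}dh^-)^2 .
\]
Put $V=(P\,du^+)^{-1}P(\partial_t-g^{ij}\partial_i\partial_j)u^+$. Then
\[
F^\pm=(\partial_t-g^{ij}\partial_i\partial_j)h^\pm-dh^\pm(V).
\]
Both $rV$ and $rF^+$ are linear in $r\bD u^+$.

Now expand $r^{1/2}F^-$ by the chain rule. Every term contains a component of $Y$, or a factor $r$ coming from a derivative of $\eta$, with the single exception of $-\eta r^{1/2}g^{ij}\Pi_{ij}$. Here $\Pi_{ij}$ is the Hessian with $\Lambda$ held fixed. For $g_A=\langle A,A\rangle$ we have $g_A^{ij}\Pi_{ij}=0$, by the choice of $\mu$. So in this term we may replace $g^{-1}$ by $g^{-1}(g_A-g)g_A^{-1}$, and $g_A-g$ is a combination of $du^+-A$ and $r$. This proves \eqref{normal}.

In the outer charts $F=M(x,Z)Y$ directly. All the coefficients extend holomorphically in $Z$, with bounded derivatives in the other variables. They therefore define analytic maps into $\cC^0_0$, and the last assertion follows.
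\end{proof}

For a difference $W=(u,b)$ let $|W|_0=\sup|u|+\sup|b|$. We call a linear map $S$ \emph{negligible} if for every $\epsilon>0$
\[
\|SW\|\le\epsilon\|W\|+C_\epsilon|W|_0,
\]
with $C_\epsilon$ uniform as $J$ shrinks. On $\bV_0$ we have $|W|_0\le C|J|^{\alpha/2}\|W\|$ for $|J|\le1$. So the norm of a negligible map on $\bV_0$ tends to zero with $|J|$. The next lemma is proved in Section \ref{appendix}.

\begin{lem}\label{lower}
The map $W\mapsto\dot Z(W)\in\cC^0_0$ is negligible. For each cutoff $\chi$, so is the map $\bV\ni W\mapsto\dot Y(\chi\cdot W)-\chi\dot Y(W)\in\cC^0_\alpha$.
\end{lem}

Let $\cL=DF(U_0)$. Differentiating \eqref{normal} and using Lemma \ref{lower}, we obtain the following facts.
\begin{itemize}
\item[(F1)] Up to a negligible map, $\cL$ is given by $M(r,\theta,s,Z(U_0))\dot Y$. Its commutator with a cutoff is negligible.
\item[(F2)] Let $R,\epsilon>0$. If $\|U-U_0\|\le R$, and if $|U-U_0|_0$ and $|J|$ are small enough, then $F(U)$ is defined and $\|DF(U)-\cL\|\le\epsilon$ on $\bV_0$.
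\end{itemize}

\begin{thm}\label{short}
For $J=[0,T]$ and all small $T$, the map $\cL:\bV_0\to\bY$ is an isomorphism, and $\|\cL^{-1}\|\le C_0$ with $C_0$ independent of $T$.
\end{thm}

In the situation of Theorem \ref{stab} we take $h_0=h_*$. The form is negative definite on $\fK$, so there is a parallel splitting $H=\fK\oplus\fK^\perp$. Near $L$ we have $\fK\subset H^+$. Since $dh_*$ takes values in $\fK^\perp$, we may choose $P$ to vanish on $\fK$. Let $\av(W)(t)\in\fK$ be the average over $(B,g_*)$ of the $\fK$-component of $u(\cdot,t)$. On $[0,\infty)$ we define $\bV_0^\delta$ and $\bY^\delta$ by the norms $\sup_je^{\delta j}\|\cdot\|_{[j,j+1]}$.

\begin{thm}\label{long}
In the situation of Theorem \ref{stab}, the map $\cL+\av:\bV_0^\delta\to\bY^\delta$ is an isomorphism for all small $\delta\ge0$. It is also an isomorphism between the time-independent elements of $\bV$ and of $\bY$.
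\end{thm}

\section{Proof of Theorems \ref{main} and \ref{stab} assuming Theorems \ref{short} and \ref{long}.}\label{nonlinear}

We first show that the gauge \eqref{gauge} can always be achieved.

\begin{lem}\label{regauge}
Reparametrizations preserve the class of $\alpha$-branched families. If $h$ is such a family and $h(0)=h_0$, then on a short interval there is a reparametrization $\Psi$ with $h\circ\Psi=h(U_0+W)$ for some $W\in\bV_0$.
\end{lem}

\begin{proof}
A reparametrization satisfies $r\circ\Psi\asymp r$, so $h^+\circ\Psi\in\cX^+$ by the chain rule. On $Q(X)$ we have $\Psi=\Psi_p+O(r^{1+\alpha})$, where $\Psi_p$ is affine and preserves $\{z=0\}$. The image of $Q(X)$ is covered by boundedly many cylinders of comparable size, all within distance $Cr$ of $p'=(\Psi(p),t)$. On each of them, $h^-$ differs from its leading term $\Pi_{p'}$ at $p'$ by $O(r^{3/2+\alpha})$. Thus
\[
h^-\circ\Psi=\Pi_{p'}\circ\Psi_p+O(r^{3/2+\alpha})\quad\text{on }Q(X).
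\]
The function $\Pi_{p'}\circ\Psi_p$ is nonzero, odd, homogeneous of degree $3/2$ in $z$, and harmonic for the pulled back metric. It depends on $p$ in a $C^\alpha$ way. This proves the first assertion.

For the second, compare nearby fibres by the flat connection, and recall that $P\,dh_0$ is close to the identity. For $y\in L$ and small $t$, the implicit function theorem gives a unique $y'\in L$ near $y$ such that
\[
a(y,t):=P(y)\big(h^+(y',t)-h_0^+(y)\big)\in N_y .
\]
Then $a\in C^{1+\alpha}$ and $a(\cdot,0)=0$. Next define $\Psi(x,t)$, near $x$, by
\[
P(x)\big(h(\Psi(x,t),t)-h_0(x)\big)=\eta\,Ea(x,t).
\]
Near $L$ this equation involves only $h^+$. Its solution is of class $C^{1+\alpha}$ and is $C^1$ close to the identity, hence a diffeomorphism. By local uniqueness $\Psi(y,t)=y'$ on $L$, so $\Psi$ preserves $L$. Differentiating the equation now gives $\bD\Psi\in\cC^0_{\alpha-1}$. Finally, the equation itself is \eqref{gauge}.
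\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Existence.} Let $R=2C_0\|F(U_0)\|+1$, which does not depend on $T$. By (F2), for small $T$ the map
\[
W\longmapsto W-\cL^{-1}F(U_0+W)
\]
has Lipschitz constant at most $1/2$ on the ball of radius $R$ in $\bV_0$. It moves $0$ by at most $R/2$, so it has a unique fixed point $W$ in this ball. The values of $Z$ and $b$ at $U_0+W$ are uniformly close to those at $U_0$. Hence $h(U_0+W)$ is positive and its coefficient $b$ vanishes nowhere. It is the required solution.

\emph{Uniqueness.} Put two solutions $h,h'$ in gauge by Lemma \ref{regauge}. The map above is a contraction on any given ball once $T$ is small. So the two gauged solutions agree for a short time.

A continuous solution $\Psi$ of $h\circ\Psi=h'$ is locally the composition of $Ph'$ with the inverse of $Ph$, for a suitable constant linear map $P$. It is therefore of class $\cX^+$, with uniform bounds on compact time intervals. So the set of times up to which $\Psi$ exists is closed as well as open.

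\emph{Analyticity.} Fix $y\in L$ and a time in $(0,T)$, and use the solution at that time as the reference section. Shift time so that this time is the endpoint of a short interval $J=[0,\tau]$. Write $h=h(U)$ on $J$. By (F2) and Theorem \ref{short}, $DF(U)$ is invertible on $\bV_0$ if $\tau$ is small.

Choose smooth vector fields $\xi_1,\dots,\xi_{n-2}$, supported near $y$, whose values at $y$ form a basis of $T_yL$. For $\lambda=(\lambda_0,\dots,\lambda_{n-2})$ near $0$, consider \eqref{F} with $\partial_t$ replaced by $(1+\lambda_0)^{-1}\partial_t$. The analytic implicit function theorem gives solutions
\[
U_\lambda=U+\frac t\tau\sum_{i\ge1}\lambda_i\,(P^\dagger\xi_i,0)+W_\lambda,\qquad W_\lambda\in\bV_0,
\]
which depend analytically on $\lambda$ and equal $U$ at $\lambda=0$. They all have the same initial value. By uniqueness, $h(U_\lambda)(\tau)$ is a reparametrization of $h((1+\lambda_0)\tau)$, by a diffeomorphism which tends to the identity as $\lambda\to0$. Hence
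\[
\lambda\longmapsto\big(u_\lambda^+(y,\tau),\,(1+\lambda_0)\tau\big)
\]
is an analytic map into the track of the branch locus near $(y,\tau)$.

By \eqref{gauge}, the $T_yL$-component of $P(u^+_\lambda-u^+)(y,\tau)$ is $\sum\lambda_i\xi_i(y)$. So this map is an immersion, and by invariance of domain it parametrizes a neighbourhood in the track. The tangent space and the leading term are determined by $du_\lambda^+(y,\tau)$ and $b_\lambda(y,\tau)$, which are analytic in $\lambda$ as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stab}]
Define $F(U,\vartheta)$ by replacing $du$ with $du+\vartheta$ everywhere, including in \eqref{chart}. Locally this adds a smooth primitive of $\vartheta$ to $u$, so Lemma \ref{form} applies. Put
\[
\widetilde F(U,\vartheta)=F(U,\vartheta)+\av(U-U_0).
\]
By Theorem \ref{long} and the implicit function theorem, $\widetilde F=0$ has time-independent solutions $U_\vartheta$ which are analytic in $\vartheta$. Let $h_\vartheta$ be the corresponding section and $c=\av(U_\vartheta-U_0)$.

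The equation says that the mean curvature vector of $h_\vartheta$ is $c^\perp$. Thus $\langle c^\perp,c^\perp\rangle$ is the divergence of the bounded $1$-form $\langle dh_\vartheta+\vartheta,c\rangle$. Its integral vanishes, since $L$ has codimension two. The normal bundle is negative definite, so $c$ is everywhere tangent. As $\langle c,c\rangle\le0$, we get $c=0$. Hence $h_\vartheta$ is maximal.

Now consider an initial value $U_\vartheta+V$ with $V$ small, and fix a small $\delta\in(0,1)$. By \eqref{normal} and (E1), the map
\[
(\vartheta,V,W)\longmapsto\widetilde F(U_\vartheta+e^{-t}V+W,\vartheta),\qquad W\in\bV_0^\delta,
\]
is of class $C^1$ near the origin, with values in $\bY^\delta$. It vanishes when $V=W=0$, and its derivative in $W$ at the origin is $\cL+\av$. So we obtain a solution $U(t)$ of $\widetilde F=0$ on $[0,\infty)$ which has the given initial value and converges to $U_\vartheta$ at the rate $e^{-\delta t}$.

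Adding a path $c(t)\in\fK$ to $u$ adds $c'(t)$ to $F$, because $\fK\subset\ker P$. The choice $c(t)=\int_0^t\av(U-U_0)$ therefore gives a solution of \eqref{flow}. This path converges exponentially, which proves the first assertion.

If the initial section $h'$ is maximal, then by uniqueness this solution is $h'\circ\Psi_t$. It converges exponentially in $C^1$, and $\Psi_t$ is recovered from it by local inversion as above. So $\Psi_t$ converges in $C^1$ to a diffeomorphism $\Psi_\infty$, and $h'\circ\Psi_\infty=h_\vartheta+c(\infty)$.
\end{proof}

\section{Carslaw's formula and the representation of solutions.}\label{representation}

We verify \eqref{carslaw} directly.

\begin{lem}\label{rep}
For $f^\pm$ as in Theorem \ref{schauder}, the unique bounded solution is
\[
v^\pm(X)=\int K^\pm(X,X')f^\pm(X')\,dX'.
\]
\end{lem}

\begin{proof}
The integrand is single-valued in $X'$. Let $m=\re(z^{1/2}\overline{z'^{1/2}})$ and $r'=|z'|$. As a function of $z$,
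\[
\Delta m=0,\qquad|\nabla m|^2=\frac{r'}{4r},\qquad(z-z')\cdot\nabla m=\frac m2\Big(1-\frac{r'}r\Big).
\]
Put $\gamma=m/\sqrt\tau$ and $e=\erf\gamma$. Since $\erf''\gamma=-2\gamma\erf'\gamma$,
\[
\Delta e+2\nabla\log K^+\cdot\nabla e
=-\frac{\gamma\erf'\gamma}{2\tau}\Big(\frac{r'}r+1-\frac{r'}r\Big)=\partial_te .
\]
So $K^-$ solves the heat equation for $X\ne X'$ and $z\neq0$.

Near a point of the diagonal off $L$, choose the same branch for both square roots. Then $m$ has a positive lower bound, so $1-e$ vanishes to infinite order as $\tau\to0$. Thus $K^--K^+$ is a smooth solution of the heat equation there. The classical theory of heat potentials now gives $(\partial_t-\Delta)v^\pm=f^\pm$ off $L$, with zero initial value.

We have $|f^\pm|\le C/r$, and for every $X$
\begin{equation}\label{shell}
\int_{d(X,X')\le\rho}\frac{dX'}{r'}\le C\rho^{n+1}.
\end{equation}
Since $|K^\pm|\le Cd(X,X')^{-n}$, summation over dyadic shells shows that $v^\pm$ is bounded.

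If $v$ is a bounded solution with zero data, then $v^2$ is a single-valued bounded subsolution off $L$. The function $|x|^2+2nt-\log r$ is a positive solution which tends to infinity at $L$ and at spatial infinity. By the maximum principle, $v^2$ lies below every positive multiple of it. Hence $v=0$.
\end{proof}

\section{H\"older estimates of the potentials and proof of Theorems \ref{schauder} and \ref{short}.}\label{potential}

In this section we assume Theorem \ref{kernel}.

\begin{proof}[Proof of Theorem \ref{schauder}]
Consider first the odd case. Put $\sigma=3/2+\alpha$ and normalize $\|f\|=1$, so that $|f|\le r^{\sigma-2}$. For $p\in L\times[0,T]$ define
\[
v_p(X)=\int K^-_p(X,X')f(X')\,dX'.
\]
By \eqref{shell}, the integral of $|f|$ over $\{d(p,X')\le\rho\}$ is at most $C\rho^{n+\sigma}$. Since $\sigma>3/2$, Theorem \ref{kernel}(1) shows that the coefficients of $v_p$ are given by convergent integrals and are bounded.

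Suppose $d(p,X)\le\rho$, and write $d=d(p,X')$. Then $v(X)-v_p(X)=I_1-I_2+I_3$, where
\[
I_1=\int_{d\le2\rho}K^-f,\qquad I_2=\int_{d\le2\rho}K_p^-f,\qquad I_3=\int_{d>2\rho}(K^--K_p^-)f .
\]
In $I_1$ we have $|f|\le C\rho^{\sigma-1}/r'$, so \eqref{shell} gives $|I_1|\le C\rho^\sigma$. For the other two terms we sum over dyadic shells about $p$:
\begin{align*}
|I_2|&\le C\sum_{j\le1}\big(\rho^{1/2}(2^j\rho)^{\sigma-1/2}+\rho^{3/2}(2^j\rho)^{\sigma-3/2}\big)\le C\rho^\sigma,\\
|I_3|&\le C\sum_{j\ge1}\rho^{5/2}(2^j\rho)^{\sigma-5/2}\le C\rho^\sigma .
\end{align*}
Here we used $3/2<\sigma<5/2$. Thus
\begin{equation}\label{point}
|v(X)-v_p(X)|\le Cd(p,X)^\sigma .
\end{equation}

If $d(p,p')=\rho$, then \eqref{point} gives $|v_p-v_{p'}|\le C\rho^\sigma$ on the spatial ball of radius $\rho$ about $p$. This difference lies in a fixed finite dimensional space. By scaling, its coefficient of $z^{1/2}$ is at most $C\rho^{1+\alpha}$, and its coefficients of $(s-s_0)z^{1/2}$ and $z^{3/2}$ are at most $C\rho^\alpha$. This says exactly that $v_p$ has the form \eqref{jet}, with $\|c_1\|_{C^{1+\alpha}}+\|c_3\|_{C^\alpha}\le C$. Both functions vanish at $t=0$.

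The function $v_p$ is harmonic and independent of time, so $(\partial_t-\Delta)(v-v_p)=f$. Take $p=p(X)$, and apply the classical Schauder estimate \cite[Chapter IV]{LSU} on a slight enlargement of $Q(X)$. Together with \eqref{point}, it gives $\|v-v_p\|_{2,X}\le Cr^\sigma$. If the enlarged cylinder meets $\{t=0\}$, we use the estimate for the initial value problem. In that case $t\le Cr^2$, so the initial value $-v_p$ is $O(r^\sigma)$ by the H\"older bounds on $c_1$ and $c_3$.

In the single-valued case take $\sigma=1+\alpha$, and let $K_p^+$ be the first order spatial Taylor polynomial of $K^+$ at $p$. Its coefficients are bounded by $Cd^{-n}$ and $Cd^{-n-1}$, and the remainder by $Cd(p,X)^2d^{-n-2}$. The same proof applies, with the exponents $0,1,2$ in place of $\frac12,\frac32,\frac52$. It gives $\|v-v_p\|_{2,X}\le Cr^{1+\alpha}$, together with the corresponding H\"older bounds on the coefficients of $v_p$. Hence $\bD v\in\cC^0_{\alpha-1}$. These bounds also control the $C^{1+\alpha}$ norm: two points which lie in a common cylinder are compared there, and two other points are compared through their feet on $L$.
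\end{proof}

We now freeze the coefficients of $\cL$ at a point $y\in L$, placed at the origin of a chart. Let $\Lambda_y=(A_y,b_y)$ be the value at $y$ of $(dh_0^+,b)$ for the reference section. Put
\[
\Pi_y=\Pi(\Lambda_y;\cdot),\qquad h_y(x)=(A_yx,\Pi_y(z)),\qquad g_y=\langle A_y,A_y\rangle .
\]
Let $F_y$ be the operator \eqref{F} with $\eta=1$, with $P$ replaced by $P(y)$, and with $g$ replaced by $\langle dh^+,dh^+\rangle$. By the proof of Lemma \ref{form}, its expression is $M(0,\theta,0,Z)Y$. At $h_y$ we have $Y=0$ and $Z=(\Lambda_y,0)$. So $h_y$ solves $F_y=0$, and the linearization $\cL_y$ of $F_y$ at $h_y$ is given by $M(0,\theta,0,(\Lambda_y,0))\dot Y$.

To compare the values of $\cL$ and $\cL_y$, we identify $\ker P(x)$ with $\ker P(y)$ by projecting along the image of $A_y$. Let $D_\rho$ be the coordinate ball of radius $\rho$. By \eqref{ext},
\begin{equation}\label{freeze}
\|M(r,\theta,s,Z(U_0))-M(0,\theta,0,(\Lambda_y,0))\|_{\cC^0_0(D_\rho)}\le C\rho^\alpha .
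\end{equation}

An element $W=(u,b)\in\bV_0$ produces the variation
\[
k^+=u^+,\qquad k^-=u^-+\partial_\Lambda\Pi(\Lambda_y;z)\big(E(du^+|_L),Eb\big)
\]
of $h_y$. Write $u^+=A_y\xi+\varphi$, with $\varphi$ orthogonal to the image of $A_y$, and set
\[
\cN W=(\varphi,\psi),\qquad\psi=k^--d\Pi_y(\xi).
\]
Choose $g_y$-orthonormal linear coordinates $(\zeta,\tilde s)$ such that $\zeta$ is a multiple of $z+\mu(g_y)\bar z$. The Laplacian $\Delta$ and the space $\cX^-$ now refer to these coordinates.

\begin{lem}\label{model}
There are radii $0<\rho_2<\rho_1$ such that $\cN$ is bounded from $\bV_0$ to $(\cX^+\times\cX^-)(D_{3\rho_1})$, and the following hold with constants independent of $T\le1$.
\begin{enumerate}
\item If the triple $W$ is supported in $D_{\rho_2}$, then $\|W\|\le C\|\cN W\|_{D_{2\rho_1}}$.
\item Every $(\varphi,\psi)\in\cX^+\times\cX^-$ with zero initial value equals $\cN W$ on $D_{\rho_2}$, for some $W\in\bV_0$ which depends on it linearly and boundedly.
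\item $\cL_yW=\pi_y(\partial_t-\Delta)\cN W$, where $\pi_y$ is a pointwise linear map which is an isomorphism in the norm of $\cC^0_{\alpha-1}\times\cC^0_{\alpha-1/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $\rho_1$ so small that $\eta=1$ and $PA_y$ is close to the identity on $D_{4\rho_1}$. We have $\Pi_y=\re(b_0\zeta^{3/2})$ with $b_0\ne0$. Let $\xi^\zeta=d\zeta(\xi)$. On $Q(X)$,
\[
\xi^\zeta=\xi_L(\tilde s)+\gamma_1\zeta+\gamma_2\bar\zeta+O(r^{1+\alpha}),
\]
where $\xi_L$ is the Taylor polynomial of $\xi^\zeta|_L$ at $p$, $\gamma_1=\partial_\zeta\xi^\zeta(p)$ and $\gamma_2=\partial_{\bar\zeta}\xi^\zeta(p)$. Hence
\[
d\Pi_y(\xi)=\tfrac32\re\big(b_0\zeta^{1/2}(\xi_L+\gamma_1\zeta+\gamma_2\bar\zeta)\big)+O(r^{3/2+\alpha}).
\]

Since $\varphi$ is normal, the variation of $\langle dh^+,dh^+\rangle$ is the Lie derivative of $g_y$ along $\xi$. So the variation of $g^{-1}(d\zeta,d\zeta)$ at $p$ is $-2\gamma_2\,g_y^{-1}(d\zeta,d\bar\zeta)$. The null covector $d\zeta$ therefore varies by $\gamma_2\,d\bar\zeta$, modulo $d\zeta$. By \eqref{ext} it follows that
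\[
k^-=u^-+\tfrac32\re(b_0\gamma_2\zeta^{1/2}\bar\zeta)
+\re\big((c\,b+\ell(du^+))(p)\,\zeta^{3/2}\big)+O(r^{3/2+\alpha}),
\]
for a constant $c\neq0$ and a fixed linear map $\ell$. The terms in $\zeta^{1/2}\bar\zeta$ cancel in $\psi$. Thus $\psi\in\cX^-$, and its coefficients are
\begin{equation}\label{coeff}
c_1=-\tfrac32b_0\,\xi^\zeta|_L,\qquad
c_3=c\,b+\big(\ell(du^+)-\tfrac32b_0\,\partial_\zeta\xi^\zeta\big)\big|_L .
\end{equation}
This proves that $\cN$ is bounded.

We can recover $W$ from $(\varphi,\psi)$ one component at a time. The gauge condition reads
\begin{equation}\label{xi}
\xi=(PA_y)^{-1}(Ea-P\varphi).
\end{equation}
The plane $(PA_y)^{-1}N$ is transverse to $TL$, and $b_0\ne0$. So $c_1$ and $\varphi|_L$ determine $a\in C^{1+\alpha}$ pointwise. Then \eqref{xi} determines $\xi\in\cX^+$, and hence $u^+$ and $w^+$. Next $c_3$ determines $b\in C^\alpha$. Finally, $u^-$ is $\psi$ minus the contribution of $(u^+,b)$. It is an element of $\cX^-$ with vanishing coefficients, that is, an element of $\cC^2_{3/2+\alpha}$.

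Each step is bounded, which proves (1). For (2), use these steps as definitions, and multiply each of $a,w^+,b,u^-$ in turn by a cutoff which equals $1$ on $D_{\rho_1}$ and is supported in $D_{2\rho_1}$. By (E1), this does not affect $\cN W$ on $D_{\rho_2}$ if $\rho_2$ is small.

For (3), every reparametrization of $h_y$ solves $F_y=0$. So the linearization annihilates $dh_y(\xi)$ off $L$, and we may evaluate it on $k-dh_y(\xi)=(\varphi,\psi)$. This variation does not change the metric to first order, and $\Delta h_y=0$. We obtain the formula in (3), with
\[
\pi_y(f^+,f^-)=\big(f^+-A_yV,\ f^--d\Pi_y(V)\big),\qquad V=(P(y)A_y)^{-1}P(y)f^+ .
\]
This map is triangular. Its first component carries the normal space isomorphically onto $\ker P(y)\cap H^+$. Since $d\Pi_y\in\cC^0_{1/2}$, it is an isomorphism in the stated norm.
\end{proof}

\begin{proof}[Proof of Theorem \ref{short}]
We write $o(1)$ for quantities which tend to zero with $T$ once the cutoffs are fixed.

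\emph{The estimate.} Let $y\in L$, and let $\chi$ be a cutoff supported in $D_\rho$, with $2\rho<\rho_2$. Let $\chi_0$ be a cutoff which equals $1$ on $D_{2\rho_1}$ and is supported in $D_{3\rho_1}$. Where $d\chi_0\neq0$, the function $\cN(\chi\cdot W)$ consists only of terms produced by $E$. By (E1) these vanish near $L$ and are negligible.

Apply Theorem \ref{schauder} to $\chi_0\cN(\chi\cdot W)$. With Lemmas \ref{model} and \ref{lower}, and then (F1) and \eqref{freeze}, we get
\begin{align*}
\|\chi\cdot W\|&\le C\|\chi\cL_yW\|+o(1)\|W\|\\
&\le C\|\chi\cL W\|+C\rho^\alpha\|\chi\dot Y(W)\|+o(1)\|W\|\\
&\le C\|\chi\cL W\|+C\rho^\alpha\|\chi\cdot W\|+o(1)\|W\| .
\end{align*}
Here $C$ does not depend on $\rho$ or $\chi$. For small $\rho$ the middle term is absorbed.

Near a point of $B\setminus L$, all terms produced by $E$ are negligible. There $\cL$ is, up to a negligible map, the operator $\partial_t-g^{ij}\partial_i\partial_j$ acting on the components of $w$ in a frame of $\ker P$. So the classical Schauder estimate gives the same inequality. Summing over a finite partition of unity made of cutoffs, we obtain $\|W\|\le C_0\|\cL W\|$ for small $T$.

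\emph{Surjectivity.} Let $y\in L$. Theorem \ref{schauder} and Lemma \ref{model} give a bounded linear map $R_y$, defined on the $f\in\bY$ supported in $D_{\rho_2}$, such that $\cL_yR_yf=f$ on $D_{\rho_2}$. Let $\chi$ be a cutoff which equals $1$ on $D_\rho$, is supported in $D_{2\rho}$, and is bounded in $\cC^0_0$ independently of $\rho$.

By (F1) and \eqref{freeze}, the operator $\chi(\cL-\cL_y)R_y$ has norm at most $C\rho^\alpha+o(1)$. So for small $\rho$ and $T$ we can define
\[
R_y'=R_y\big(1+\chi(\cL-\cL_y)R_y\big)^{-1}.
\]
It satisfies $\cL R_y'f=f$ on $D_\rho$. Near points of $B\setminus L$ the classical theory provides such local right inverses.

Choose finitely many of these maps $R'_j$ whose balls cover $B$. Let $\chi_j$ be a subordinate partition of unity, and let $\chi_j'$ be cutoffs, supported in the same balls, with $\chi'_j\chi_j=\chi_j$. Put $Rf=\sum_j\chi_j'\cdot R'_j(\chi_jf)$. By (F1) we have $\cL R=1+o(1)$, and so $\cL$ is onto.
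\end{proof}

\section{The heat kernel near the branch set.}\label{expansion}

\begin{proof}[Proof of Theorem \ref{kernel}]
The first assertion follows from $|\erf|\le1$. The kernel is homogeneous of degree $-n$ under parabolic dilations, and it is invariant under translations in $(s,t)$. So we may assume that $p=0$ and $d=1$.

Put $\omega=z^{1/2}$ and $\omega'=z'^{1/2}$. If $d(0,X)\le1/2$, then $d(X,X')\ge1/2$. On this compact set $K^-$ is a smooth function of $(\omega,s,t,\omega',s',t')$. Indeed, when $\tau$ is small, $|x-x'|$ is bounded below, and the Gaussian factor dominates every derivative of the error function.

The function $K^-$ is odd in $\omega$. Give $\omega,s,t$ the weights $\frac12,1,2$. The monomials of weight less than $\frac52$ in its Taylor series are then those which are linear in $\omega$, bilinear in $\omega$ and $s$, or cubic in $\omega$. Let $K_p^-$ be their sum. Its coefficients are bounded, and
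\[
|K^--K_p^-|\le C\big(|\omega|(|s|^2+|t|)+|\omega|^3(|s|+|t|)+|\omega|^5\big)\le Cd(0,X)^{5/2}.
\]

It remains to see that the cubic term is harmonic. Put $\Omega=\omega\overline{\omega'}$ and $m=\re\Omega$, and let $G$ be the value of $K^+$ at $z=0$. For $\tau>0$,
\[
K^-=G\exp\Big(\frac{2\re\Omega^2-r^2}{4\tau}\Big)\,\frac2{\sqrt\pi}\Big(\frac m{\tau^{1/2}}-\frac{m^3}{3\tau^{3/2}}+\cdots\Big).
\]
The cubic term is $2\pi^{-1/2}\tau^{-3/2}G$ times
\[
\frac{m\re\Omega^2}2-\frac{m^3}3
=\frac{\re\Omega^3+|\Omega|^2m}4-\frac{\re\Omega^3+3|\Omega|^2m}{12}
=\frac{\re\Omega^3}6 .
\]
So it has the form $\re(k_3z^{3/2})$, as required.
\end{proof}

\section{Decay estimates for the linearized flow.}\label{decay}

\begin{proof}[Proof of Theorem \ref{long}]
Write $\widetilde\cL=\cL+\av$. The map $\av$ is negligible, so Theorem \ref{short} and the commutator statement in (F1) hold for $\widetilde\cL$. This operator commutes with time translations. By (E1), its value at time $t$ depends only on the triple $(w,a,b)$ at times in $[t-2r_0^2,t]$. Norms on subintervals will mean norms of this triple.

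\emph{Step 1: finite intervals.} Suppose $\widetilde\cL W=f$ has been solved on $[0,T_1]$. Extend the triple a little further by the reflection $W(T_1+t)=3W(T_1-t)-2W(T_1-2t)$. The error $f-\widetilde\cL W$ vanishes for $t\le T_1$. Solve it away by Theorem \ref{short}, with zero initial value at $T_1$.

For this correction, the terms produced by $E$ vanish to infinite order at $T_1$. So the equation gives $\partial_tw=0$ there, and the correction extends by zero to earlier times. The steps can be taken of a fixed length, and uniqueness also holds step by step. Hence $\widetilde\cL:\bV_0\to\bY$ is an isomorphism on every finite interval.

\emph{Step 2: decay in $L^2$.} Let $f\in\bY^\delta$, and let $W$ be the solution on $[0,\infty)$. Let $k$ be the variation of $h_*$ which $W$ produces through \eqref{chart}, and let $\nu=k^\perp$. Off $L$, the maximal section is smooth in graph coordinates. The formula for the variation of the mean curvature gives
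\[
\partial_t\nu-\Delta^\perp\nu-\langle\nu,\mathrm{II}_{ij}\rangle\mathrm{II}^{ij}+\av(W)=f^\perp ,
\]
where $\mathrm{II}$ is the second fundamental form of $h_*$. Note that $\av(W)$ is the average of the $\fK$-component of $\nu$.

Give $H$ the positive definite metric $(\ ,\ )$ obtained by changing the sign of the form on the normal bundle. The flat derivative of $\nu$ then satisfies $|d\nu|^2=|\nabla^\perp\nu|^2+\sum\langle\nu,\mathrm{II}_{ij}\rangle^2$. The section $\nu$ is bounded. Also $d\nu$, $\partial_t\nu$ and $f$ are bounded by $C(r^{\alpha-1}+r^{-1/2})$, so they lie in $L^2$. We may therefore integrate by parts, with no contribution from $L$:
\begin{equation}\label{energy}
\frac12\frac d{dt}\int|\nu|^2+\int\big(|d\nu|^2+|\av(W)|^2\big)=\int(f^\perp,\nu).
\end{equation}

The second integral is at least $\delta_0\int|\nu|^2$ for some $\delta_0>0$. Otherwise there would be normal sections of unit $L^2$ norm for which it tends to zero. By the Sobolev inequality they do not concentrate near $L$. By Rellich's theorem, a subsequence would converge to a nonzero parallel normal section with zero average in $\fK$, which is absurd. So for $0\le\delta<\min(\delta_0,1)$, \eqref{energy} gives
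\begin{equation}\label{L2}
\|\nu(t)\|_{L^2}\le Ce^{-\delta t}\|f\|_{\bY^\delta}.
\end{equation}

\emph{Step 3: decay in the full norm.} We claim that if $\nu$ vanishes on a time interval, then $W$ vanishes on it after time $2r_0^2$ has elapsed. Indeed, in this case $k=dh_*(\xi)$ with $\xi=(P\,dh_*)^{-1}\eta Ea$. We know that $|k^-|\le Cr^{3/2}$. Since the leading coefficient of $h_*^-$ vanishes nowhere, $\xi|_L$ must be tangent to $L$, and so $a=0$. After time $r_0^2$ we have $Ea=0$ and $k=0$. Then $u^+=0$, and the leading term of $k^-$ gives $b=0$. After a further time $r_0^2$ we have $u=k=0$, which proves the claim.

By the claim and the Arzel\`a--Ascoli theorem, for every $\epsilon>0$ and $j\ge4$,
\begin{equation}\label{ehrling}
|W|_{0,[j-2,j+1]}\le\epsilon\|W\|_{[j-4,j+1]}+C_\epsilon\sup_{[j-3,j+1]}\|\nu\|_{L^2}.
\end{equation}
Let $\chi(t)$ vanish for $t\le j-1$ and equal $1$ for $t\ge j$. Apply Step 1 to $\chi\cdot W$ on $[j-1,j+1]$. The commutator is negligible. So by \eqref{ehrling} and \eqref{L2}, the numbers $n_j=\|W\|_{[j,j+1]}$ satisfy
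\[
n_j\le\epsilon(n_j+n_{j-1}+\dots+n_{j-4})+C_\epsilon e^{-\delta j}\|f\|_{\bY^\delta}.
\]
Step 1 also bounds $n_0,\dots,n_3$. Taking $5\epsilon e^{4}\le1/2$, we get $\sup_je^{\delta j}n_j\le C\|f\|_{\bY^\delta}$ by induction. This proves the first assertion.

\emph{Step 4: the stationary problem.} If $W$ is independent of time and $\widetilde\cL W=0$, then $\nu=0$ by \eqref{energy}, and so $W=0$.

Given a time-independent $f$, let $W$ be the bounded solution on $[0,\infty)$, obtained by taking $\delta=0$. The averages $j^{-1}\int_j^{2j}W(t+t')\,dt'$ are uniformly bounded in norm. On any fixed time interval they satisfy the gauge condition and the same equation for large $j$. A subsequence converges locally uniformly to a time-independent $\overline W\in\bV$, and $\widetilde\cL\overline W=f$.
\end{proof}

\section{Appendix: the lower order terms.}\label{appendix}

\begin{proof}[Proof of Lemma \ref{lower}]
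By the usual interpolation inequalities, each of
\begin{equation}\label{interp}
\|u^+\|_{C^\alpha},\qquad\sup|du^+|+\sup|b|,\qquad
\|u\|_{C^\alpha(r\ge\rho)}+\|du\|_{C^\alpha(r\ge\rho)}
\end{equation}
is at most $\epsilon\|W\|+C_{\epsilon,\rho}|W|_0$, uniformly as $J$ shrinks. This gives the following criterion. Suppose that a linear map is bounded into $\cC^0_{\sigma'}$, and that on each set $\{r\ge2\rho\}$ its $C^\alpha$ norm is controlled by the quantities \eqref{interp}. Then it is negligible as a map into $\cC^0_\sigma$ for every $\sigma<\sigma'$. Indeed, on $\{r\le3\rho\}$ we gain a factor $C\rho^{\sigma'-\sigma}$.

By (E1), the $\cC^0_0$ norm of the component $\dot\Lambda$ of $\dot Z$ is bounded by the second quantity in \eqref{interp}. The other components satisfy the criterion with $\sigma'=\alpha$ and $\sigma=0$. This proves the first assertion.

For the second, write
\[
E(\chi f)-\chi Ef=E\big((\chi-\chi(p))f\big)-(\chi-\chi(p))Ef .
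\]
By (E1) this is $O(r)\sup|f|$ on $Q(X)$, where the supremum is taken within distance $Cr$ of $p$. Apply this bound to $f-f(p)$. For the constant $f(p)$ use (E2) instead, noting that $\chi$ is independent of $z$ near $L$ and that its variation in time contributes $O(r^2)$. We obtain
\[
\|E(\chi f)-\chi Ef\|_{\cC^2_{1+\alpha}}\le C\|f\|_{C^\alpha}.
\]
Now $\chi\cdot W$ differs from the pair $(\chi u,\chi b)$ by the section $\eta P^\dagger(E(\chi a)-\chi Ea)$. Since $\cC^2_{1+\alpha}\subset\cX^+$ and $\|a\|_{C^\alpha}\le C\|u^+\|_{C^\alpha}$, this difference is negligible.

It remains to expand $\dot Y(\chi u,\chi b)-\chi\dot Y(u,b)$. One group of terms consists of $u^+d\chi-E(u^+d\chi|_L)$ and the scaled derivatives of $E(u^+d\chi|_L)$. By \eqref{ext}, their $\cC^0_\alpha$ norms are at most $C\|u^+\|_{C^\alpha}$. Each remaining term contains a scaled derivative of $\chi$, or the commutator of $E$ and $\chi$ applied to $du^+|_L$ or $b$. These terms satisfy the criterion with $\sigma'=1$ and $\sigma=\alpha$.
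\end{proof}

\end{document}
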